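# Calabi–Yau threefolds have no wild automorphisms

Claude

*Autonomous unpublished manuscript*

**Abstract.** An automorphism is *wild* if it preserves no nonempty proper Zariski closed subset. Reichstein, Rogalski and Zhang conjectured that a projective variety with a wild automorphism is an abelian variety. We prove this in dimension three by settling the remaining case, that of Calabi–Yau threefolds. More precisely, every automorphism of a Calabi–Yau threefold has a periodic point or a periodic elliptic curve.

## 1. Introduction

**Conjecture** (Reichstein–Rogalski–Zhang [RRZ, Conjecture 0.3]). *A complex projective variety with a wild automorphism is an abelian variety.*

The conjecture comes from noncommutative geometry: for a σ-ample line bundle L, the twisted homogeneous coordinate ring B(X,L,σ) is projectively simple exactly when σ is wild. Cantat and Paris-Romaskevich [CPR] made the related conjecture that a compact Kähler manifold with an automorphism whose orbits are all dense is a torus. They single out Calabi–Yau threefolds as the first nontrivial case.

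In this paper a *Calabi–Yau threefold* is a smooth complex projective threefold with torsion canonical bundle and finite fundamental group.

**Previous results.** The conjecture holds in dimension at most two [RRZ, Theorem 6.5]. Oguiso and Zhang proved that a projective threefold with a wild automorphism is abelian or Calabi–Yau [OZ, Theorem 1.2]. Jia and Wang proved that a compact Kähler threefold with a wild automorphism is a torus or Calabi–Yau [JW, Theorem 1.7].

The Calabi–Yau case had been excluded only under additional hypotheses, chiefly a conjectural nonvanishing statement for nef divisors. See Kirson [Ki, Theorem 4.7], [OZ, Theorem 7.4] and [JW, Proposition 1.8]. Semiampleness criteria such as that of Liu and Svaldi [LS] assume c₃ ≠ 0, whereas a wild automorphism forces c₃ = 0.

**New results.** The following statements are unconditional. *Periodic* means invariant under a positive iterate.

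**Theorem A.** *Every automorphism of a Calabi–Yau threefold has a periodic point or a periodic smooth elliptic curve.*

The second alternative is needed (Example 6.2).

**Theorem B.** *A complex projective threefold with a wild automorphism is an abelian variety. A compact Kähler threefold with a wild automorphism is a complex torus.*

Thus the conjectures of [RRZ] and [CPR] both hold in dimension three. We do not settle them in higher dimension, but we obtain the following cases. Here q(X) = h¹(X,𝒪_X).

**Corollary C.** *Let X be a complex projective variety of dimension d with a wild automorphism. Then X is an abelian variety in each of these cases:*

1. *κ(X) ≥ 0 and q(X) ≥ d − 4, which includes all fourfolds with κ ≥ 0;*
2. *X is not uniruled and q(X) ≥ d − 3.*

**Method.** The last step in our proof of Theorem A parallels the approach of Chen, Lin and Oguiso to irregular varieties [CLO, §§5–6]. They use an equivariant fibration, the Albanese map, to confine indeterminacy and singularities to finitely many fibres, and then play those fibres against the density of an orbit. Related arguments appear in [RRZ, OZ].

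A Calabi–Yau threefold has trivial Albanese map. Our main argument works modulo p. Over a finite field every point is periodic. If there are no periodic points in characteristic zero, none of these points can be isolated in its fixed locus. This produces many periodic curves, then periodic surfaces, and finally an invariant fibration by abelian surfaces.

We have no bound on the degree of this fibration as p varies, so we cannot lift it. However, the second Chern class is carried by curves in finitely many fibres, and we bound their degrees independently of p. These curves lift to characteristic zero. The use of a uniform degree bound to return from characteristic p goes back to Mori.

## 2. Conventions and standard facts

Curves and surfaces are integral and projective. We write ≡ for numerical equivalence, N¹ for the space of divisor classes modulo ≡, and ρ for its dimension.

Let g be an automorphism of a smooth projective variety and let H be ample. Put H_n = (gⁿ)\*H. Call a curve C **bounded** if its numerical class is periodic. There are only finitely many classes of curves of a given degree. Hence C is bounded if and only if the sequence H_n·C = H·gⁿ(C), n ≥ 0, is bounded. In particular, every component of an effective ℚ-cycle of dimension one with periodic class is bounded. Replacing g by an iterate does not affect boundedness or wildness.

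For a surface S over an algebraically closed field, let μ: S̃ → S be the minimal resolution of its normalization. Automorphisms of S lift to S̃. We use four standard facts.

**(F1) Hodge index theorem.** On a smooth surface, let a ≠ 0 and b be numerical classes with a² ≥ 0 and a·b = 0. Then b² ≤ 0, with equality only if b is a multiple of a. Consequently, an automorphism fixing a class of positive square has finite order on N¹.

**(F2) Gizatullin's theorem.** Let h be an automorphism of a smooth surface and let A be nef and big. Suppose that (hⁿ)\*A·A grows at most polynomially. Then either h has finite order on N¹, or h is *parabolic*. In the parabolic case there is an h-equivariant fibration onto a curve, and (hⁿ)\*A/n² converges to a positive multiple of its fibre class. For the existence of the fibration see [Gi], and [XY, Theorem 2.7] for all surfaces in arbitrary characteristic.

**(F3) Adjunction.** If S lies in a smooth threefold with trivial canonical bundle, then K_S̃ + Δ ≡ μ\*(S|_S) with Δ effective. This follows from the conductor formula and the negativity lemma.

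**(F4) Finite fields.** Let k be the algebraic closure of a finite field, and consider an automorphism of a projective k-variety. Every closed point is periodic. If the automorphism fixes an ample numerical class, it has finite order, because it lies in a group scheme of finite type over a finite field. In particular, automorphisms of curves over k have finite order.

**Lemma 2.1.** *Let g be an automorphism of a smooth projective threefold. Suppose that (g\* − 1)^m H ≡ 0 for some m, and that H_n·H² is unbounded. Then the class H_n is a polynomial in n ∈ ℤ of degree r ≥ 2. Its leading coefficient D is a g-invariant nef rational class, and*

$$D\cdot H^2>0,\qquad D^2\cdot H=0,\qquad D\cdot C=0\ \text{ for every bounded curve } C.$$

*Proof.* The binomial formula shows that H_n is a polynomial, and it is nonconstant by hypothesis. The nonzero class D = lim H_n/n^r is nef and invariant, and it vanishes on bounded curves. Being nef and nonzero, it satisfies D·H² > 0. Since H_n·H² > 0 for all n ∈ ℤ, the degree r is even. Finally, H_n²·H = H²·H_{−n} has degree r, so its coefficient D²·H of n^{2r} vanishes. ∎

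## 3. Reduction modulo p

Sections 3–5 prove the following statement.

**Theorem 3.1.** *An automorphism f of a simply connected Calabi–Yau threefold X has a periodic point or a bounded curve.*

Such an X has trivial canonical bundle and H¹(𝒪_X) = H²(𝒪_X) = 0. The group Pic X = H²(X,ℤ) is torsion-free. Fix a very ample divisor H. By Yau's theorem,

$$c_2(X)\cdot H>0,$$

since X is not covered by a torus.

The next lemma uses Lefschetz formulas as in [RRZ, OZ].

**Lemma 3.2.** *Suppose that f has no periodic point. Then:*

1. *some iterate of f acts unipotently on Pic X;*
2. *(fⁿ)\*H·H² is unbounded;*
3. *χ(X,L) = 0 for every periodic L ∈ Pic X.*

*Proof.* (1) The Lefschetz numbers of all positive iterates vanish. Hence f\* has the same eigenvalues on even and on odd cohomology. The odd cohomology is H³, which is primitive because H⁵ = 0. So the invariant Hermitian form $i\int\alpha\wedge\bar\beta$ is definite on each H^{a,3−a}. All eigenvalues therefore have modulus one, and by Kronecker's theorem they are roots of unity.

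(2) Otherwise the class of H is periodic, and an iterate of f lies in Aut⁰(X). This group is trivial, because H⁰(T_X) = H⁰(Ω²_X) = 0. Then every point is periodic.

(3) Suppose h\*L ≅ L for an iterate h. A choice of isomorphism gives invertible operators Θ_i on Hⁱ(X,L). The holomorphic Lefschetz formula gives Σ(−1)ⁱ tr(Θ_i^j) = 0 for all j ≥ 1. So the eigenvalues in even and odd degrees agree with multiplicity, and χ(L) = 0. ∎

**Until the end of Section 5, assume that f has neither a periodic point nor a bounded curve.** Replace f by an iterate acting unipotently on Pic X.

**Proposition 3.3.** *Let N be any positive number. There exist a prime p ≥ 5, a smooth projective threefold Y over $k=\overline{\mathbb F}_p$, an automorphism g of Y, and a very ample divisor H on Y, such that*

$$K_Y\sim 0,\qquad \rho(Y)\le b_2(X),\qquad c_2(Y)\cdot H=c_2(X)\cdot H,$$

*the hypotheses of Lemma 2.1 hold, and:*

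- **(P1)** *every closed point of Y lies on a bounded curve;*
- **(P2)** *every bounded curve C lies on a surface containing infinitely many curves numerically equivalent to C in Y;*
- **(P3)** *χ(Y,L) = 0 for every periodic L ∈ Pic Y;*
- **(P4)** *every bounded curve has H-degree greater than N.*

*Proof.* Choose a finitely generated subring R ⊂ ℂ, smooth over ℤ[1/6], and a smooth projective model 𝒳 → Spec R with geometrically connected fibres. We may assume that f, the very ample divisor H, the trivialization of the canonical bundle and a relation (f\* − 1)^m H ∼ 0 all extend to 𝒳. We may also assume that H¹(𝒪) and H²(𝒪) vanish on every fibre.

For d > 0, let ℳ_{γ,d} be the stack of morphisms u from smooth connected projective curves of genus γ to the fibres of 𝒳, with deg u\*H = d. It is open in the stack of stable maps, and so is of finite type over R. Curves of degree at most N have geometric genus at most N². After localizing R, we may assume that every irreducible component of ℳ_{γ,d} with d ≤ N and γ ≤ N² dominates Spec R.

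Let s be a closed point of Spec R, let Y be the geometric fibre at s, and let g be the induced automorphism. Intersection numbers and ℓ-adic Betti numbers are constant in the family. This gives all the assertions preceding (P1).

We use the following observation twice.

> (†) Let Z be of finite type over R, and let z be a closed point over s with dim 𝒪_{Z,z} ≥ dim R + e. If no component of Z through z dominates Spec R, then dim_z Z_s ≥ e + 1.

Indeed, some nonzero a ∈ R is nilpotent near z, and so dim 𝒪_{Z,z} ≤ dim R/(a) + dim_z Z_s.

*Proof of (P1).* A closed point of Y is fixed by some gⁿ. The fixed scheme of fⁿ is locally cut out in 𝒳 by three equations, so its local dimension at that point is at least dim R. Its generic fibre is empty. By (†), the point lies on a curve fixed pointwise by gⁿ.

*Proof of (P4).* Let u be the normalization map of a bounded curve C ⊂ Y, of geometric genus γ and degree d. We claim that

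> (‡) no component of ℳ_{γ,d} through [u] dominates Spec R.

Such a component would contain a map u′ to the complex variety X. The degrees of the pullbacks of all the line bundles (fⁿ)\*H are locally constant on ℳ_{γ,d}. So the image of u′ would be a bounded curve in X, contrary to assumption. This proves (‡), and our choice of R then gives d > N.

*Proof of (P2).* Keep this notation. The stack of smooth genus γ curves over R is smooth of relative dimension 3γ − 3, for every γ ≥ 0. Choose a smooth chart V around the source of u, of relative dimension e over that stack, with universal curve 𝒞 → V. The scheme Z = Hom_V(𝒞, 𝒳_V) is then, near [u], a smooth chart of ℳ_{γ,d} of relative dimension e. The standard deformation estimate [Ko, Theorem II.1.7] gives

$$\dim\mathcal O_{Z,[u]}\ \ge\ \dim V+\chi(u^*T_Y)=(\dim R+3\gamma-3+e)+3(1-\gamma)=\dim R+e.$$

By (†) and (‡), Z_k has dimension at least e + 1 at [u].

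The maps isomorphic to u form a constructible subset of Z_k of dimension at most e. Choose an irreducible one-dimensional family of maps u_t through [u] that is not contained in the closure of this subset. After shrinking the family around [u], every u_t is birational onto its image. The images are numerically equivalent to C, and the general one differs from C. The closure of their union is the required surface.

*Proof of (P3).* The scheme Pic_{𝒳/R} is étale over R, since H¹(𝒪) and H²(𝒪) vanish on the fibres. So the fixed locus of (fⁿ)\* is open in it. If (gⁿ)\*L ≅ L, a connected neighbourhood of [L] in this locus dominates Spec R. It therefore contains a periodic line bundle on X with the same Euler characteristic as L. Now apply Lemma 3.2(3). ∎

Fix (Y,g,H) as in the proposition; N will be chosen at the end of Section 5. All the listed properties persist when g is replaced by an iterate. Let r and D be given by Lemma 2.1.

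Riemann–Roch reads χ(L) = L³/6 + c₂(Y)·L/12. Applying (P3) to the multiples of a periodic L gives L³ = 0. Periodic line bundles form a group, so

$$L_1\cdot L_2\cdot L_3=0\quad\text{for all periodic } L_1,L_2,L_3\in\operatorname{Pic}Y. \tag{3.1}$$

## 4. An abelian fibration in characteristic p

**Lemma 4.1.** *Given infinitely many periodic surfaces in Y, there is a nonconstant rational function that is invariant under an iterate of g and whose divisor is supported on those surfaces.*

*Proof.* Since Pic(Y)⊗ℚ is finite-dimensional, some nontrivial integral combination of the surfaces is the divisor of a function φ. An iterate of g preserves this divisor, so it multiplies φ by an element of k\*. That element is a root of unity. ∎

Call a surface S ⊂ Y **null** if it is periodic and D·H·S = 0.

**Lemma 4.2.** *There are infinitely many null surfaces.*

*Proof.* For a periodic numerical class β, let I_β ⊂ Hilb(Y) be the closure of the locus of curves of class β. It is projective, because integral curves of a given degree have finitely many Hilbert polynomials. Let Z_β ⊂ Y be the union of its members. Both I_β and Z_β are closed and periodic.

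**Case 1: Z_β ≠ Y for every periodic β.** By (P1) and (P2), every closed point lies on a two-dimensional component of some Z_β. Hence there are infinitely many periodic surfaces. By Lemma 4.1, after passing to an iterate, there is a pencil without fixed components all of whose members E are invariant. If D·H·E = 0, all components of its members are null, and we are done.

Suppose that D·H·E > 0. Let K be an algebraic closure of k(t). The generic member of the pencil, viewed in Y_K, has a component Σ with D·H·Σ > 0. This component is periodic. It dominates Y, since the pencil has no fixed component.

The numbers H_n·H·Σ are unbounded and grow polynomially, so an iterate of g is parabolic on the resolution of Σ. By (F2), a dense subset of Σ is covered by curves with a single periodic class β ∈ N₁(Y_K) = N₁(Y). These curves are K-points of I_β, so Σ ⊂ (Z_β)_K. Thus Z_β = Y, a contradiction.

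**Case 2: Z_β = Y for some periodic β.** Consider the irreducible closed periodic subsets T ⊂ I_β whose general member is integral and whose members cover Y. Choose one of minimal dimension. Let τ: U → T be the universal family and ψ: U → Y the evaluation map. The scheme U is integral, being flat over T with integral generic fibre. Passing to an iterate, assume that g acts on T and U.

Clearly dim T ≥ 2. It suffices to find a null surface through a general closed point x ∈ Y.

*Case 2a: dim T ≥ 3.* The members of T passing through x form a periodic closed subset, since x is periodic. It has a component T′ of dimension dim T − 2 ≥ 1 whose general member is integral. By minimality the members of T′ do not cover Y. So they sweep out a periodic surface S containing x.

Restrict the family to a general curve in T′ and resolve. We obtain a smooth fibred surface W with a surjection w: W → S. Its fibre class Φ satisfies w\*D·Φ = D·β = 0. There is also a horizontal curve Γ ⊂ W contracted to x, so w\*D·Γ = 0. For large j we have (Γ + jΦ)² > 0. Since w\*D is nef, (F1) gives w\*D ≡ 0. Hence S is null.

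*Case 2b: dim T = 2.* Now ψ is generically finite. Replace T by T̃, and U by the pulled-back family. Let A be ample on T and put A_n = (gⁿ)\*A. Since ψ\*H is big, there is c > 0 such that cψ\*H − τ\*A is an effective ℚ-class. Applying gⁿ, we find that

$$c\,\psi^*H_n-\tau^*A_n\quad\text{is effective for every } n. \tag{4.1}$$

Intersecting with τ\*A·ψ\*H shows that A_n·A grows at most polynomially. So (F2) applies to T.

Suppose first that g has finite order on N¹(T). By (F4) we may assume that g acts trivially on T. Let y ∈ U lie over x. As x is general, τ is smooth at y and ψ is quasi-finite at y. Some gⁿ fixes y. Its fixed scheme is the inverse image of the diagonal under

$$(\mathrm{id},g^n):U\to U\times_TU.$$

Since τ is smooth of relative dimension one at y, this diagonal is defined by one equation near (y,y). So y lies on a surface fixed pointwise by gⁿ. Its image is a surface S through x, also fixed pointwise. Then H_{nj}·H·S is independent of j, and S is null.

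Suppose next that g is parabolic on T. Let Φ denote a fibre of its invariant fibration, so that A_n/n² → aΦ with a > 0. By (F4) every such fibre is periodic. Hence x lies on a periodic surface S that is the image of a component of τ\*Φ, for some fibre Φ.

If r > 2, then S is null, because (F2) applied to S̃ gives H_n·H·S = O(n²). If r = 2, divide (4.1) by n², intersect with ψ\*D·ψ\*H, and let n → ∞. This gives

$$0\le a\,\tau^*\Phi\cdot\psi^*D\cdot\psi^*H\le c\,(\deg\psi)\,D^2\cdot H=0,$$

and again S is null. ∎

**Proposition 4.3.** *After replacing g by an iterate, there is a morphism π: Y → B onto a smooth curve with π_\*𝒪_Y = 𝒪_B and π∘g = π. Its geometric generic fibre is an abelian surface.*

*Proof.* Apply Lemma 4.1 to the null surfaces. We get an invariant function φ with div φ = E − E′, where E and E′ are effective, have no common component, and satisfy D·H·E = 0.

Restrict to a smooth surface in |H|. There D is nonzero and isotropic, E is orthogonal to D, and E² = E·E′ ≥ 0. By (F1), E·E′·H = 0 and the restrictions of E and D are proportional. The first conclusion says that E and E′ are disjoint, so φ is a morphism. The second, together with weak Lefschetz, says that E is a positive multiple of D in N¹(Y).

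Let π be the Stein factorization of φ. By (F4) we may assume that g acts trivially on B. Since D vanishes on bounded curves, every bounded curve lies in a fibre of π.

The geometric generic fibre F̄ is integral, because the base is a curve [Ba, Chapter 7]. A periodic point of g on F̄ would give a periodic curve dominating B. So there is no such point. The normalization F̄^ν is therefore smooth, since its finitely many singular points would be periodic.

By Patakfalvi–Waldron [PW, Theorems 1.1 and 1.2], the conductor divisor on the normalization of a reduced geometric generic fibre of such a fibration is divisible by p − 1. Thus

$$K_{\bar F^\nu}+(p-1)C\sim0,$$

where C is an effective integral divisor and (p − 1)C is the conductor divisor. If C ≠ 0, the canonical class is not nef. Then the smooth surface F̄^ν contains a curve of canonical degree −1, −2 or −3. None of these numbers is divisible by p − 1 ≥ 4, so C = 0. As F̄ is Gorenstein, it is normal, and hence smooth with trivial canonical bundle.

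For a closed fibre F, property (P3) gives χ(𝒪_F) = χ(𝒪_Y) − χ(𝒪_Y(−F)) = 0. In characteristic at least 5, a smooth surface with trivial canonical bundle and χ(𝒪) = 0 is abelian, by the Bombieri–Mumford classification (see [Ba]). ∎

## 5. The singular fibres

**Lemma 5.1.** *There is a constant M, depending only on b₂(X), with the following property. If Σ n_iS_i is a fibre of π, with distinct components S_i, then n_i/gcd(n₁,n₂,…) ≤ M for all i.*

*Proof.* We may assume that the fibre is reducible. Its components are periodic, and it is connected. Fix S = S_i and work on μ: S̃ → S. Write K for K_S̃ and H for μ\*H, and put

$$G=-\mu^*(S|_S),\qquad G_j=\mu^*(S_j|_S)\quad(j\ne i).$$

Each G_j is effective, with G_j·H > 0 if S_j meets S and G_j = 0 otherwise. Also n_iG ≡ Σ_{j≠i} n_jG_j. So G is an effective ℚ-class with G·H > 0.

By (3.1), G² = G·G_j = G_j² = 0. By (F1), G_j is a positive multiple of G whenever S_j meets S. By (F3),

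$$K+\Delta\equiv-G,\qquad\Delta\ge0. \tag{5.1}$$

**Claim.** *There is a curve ℓ on S̃ with 0 < G·ℓ ≤ 3.*

Since K·H < 0, the surface S̃ is birationally ruled. It therefore carries a nef curve ℓ₀ with K·ℓ₀ ∈ {−2, −3}, namely a general fibre of a ruling or the pullback of a general line in ℙ². By (5.1), 0 ≤ G·ℓ₀ ≤ 3. So we may suppose that G·ℓ₀ = 0.

Then (F1) shows that ℓ₀ is a positive multiple of G, so K·G < 0. For large m, the class mG − K has positive square. It is fixed by any iterate of g preserving S. That iterate has finite order on N¹(S̃), so *every curve in S is bounded*.

Put t = H²/(2H·G), computed on S̃, and let

$$L=H-tG=\mu^*(H+tS).$$

Then L² = 0, L·H > 0 and L·G > 0.

We show that L is nef. Otherwise there are a curve C ⊂ S and a rational ε > 0 with ((1+ε)H + tS)·C < 0. In particular S·C < 0. By (P2), infinitely many curves in Y are numerically equivalent to C, and all of them must lie in S. So L + εH is negative on infinitely many curves of S̃. But L + εH has positive square and positive H-degree, so a multiple of it is effective. This is a contradiction.

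Now (5.1) gives K·L < 0. By Riemann–Roch, h⁰(mL) is unbounded for sufficiently divisible m. The moving part P of such a system is nef and nonzero, and P·L = 0. By (F1), P is a multiple of L and P² = 0, so |P| is base point free and defines a fibration onto a curve. A general fibre ℓ of its Stein factorization is a positive multiple of L. Thus ℓ² = 0 and K·ℓ < 0, which forces K·ℓ = −2. By (5.1), 0 < G·ℓ ≤ 2. The claim is proved.

Choose such a curve ℓ_i for every component, and put a_{ij} = S_j·μ_\*ℓ_i ∈ ℤ. Then:

- −3 ≤ a_{ii} ≤ −1;
- for j ≠ i, a_{ij} ≥ 1 if S_i meets S_j, and a_{ij} = 0 otherwise;
- Σ_j a_{ij}n_j = 0.

If S_i meets S_j, it follows that a_{ij}n_j ≤ 3n_i. Exchanging i and j gives n_i ≤ 3n_j. Hence a_{ij} ≤ 9.

A real vector (x_j) in the kernel of (a_{ij}) satisfies

$$\sum_{j\neq i}a_{ij}n_j\Big(\frac{x_j}{n_j}-\frac{x_i}{n_i}\Big)=0\quad\text{for every } i.$$

Taking i with x_i/n_i maximal and using connectedness, we see that the kernel is spanned by (n_j). Any numerical relation among the S_j lies in this kernel, and the fibre is not numerically trivial. So the S_j are independent in N¹(Y), and there are at most b₂(X) of them.

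Thus (a_{ij}) belongs to a finite set of matrices depending only on b₂(X). Each matrix determines the primitive vector proportional to (n_j). ∎

**Proposition 5.2.** *Y contains a bounded curve of degree at most 2M²·(c₂(X)·H).*

*Proof.* Let Y_η be the generic fibre of π. It is smooth. Its cotangent bundle is trivial, since it becomes trivial over the algebraic closure. So the restriction of Ω_Y to Y_η is an extension of 𝒪^{⊕2} by 𝒪, and it has a filtration with three trivial quotients of rank one.

Extend this to a filtration of Ω_Y by saturated subsheaves. The quotients have the form 𝓘_{Z_α}⊗𝒪_Y(V_α), for α = 1, 2, 3. Here Z_α has codimension at least two, and V_α is an integral divisor supported in fibres of π. Since ΣV_α ∼ K_Y ∼ 0, Whitney's formula gives

$$c_2(Y)\equiv\sum_\alpha[Z_\alpha]-\frac12\sum_\alpha V_\alpha^2, \tag{5.2}$$

where [Z_α] is the effective integral 1-cycle of Z_α.

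Divisors in distinct fibres are disjoint, so each V_α² can be computed one fibre at a time. Let V = Σ a_iS_i be an integral divisor supported in one fibre. Let m_i ≤ M be the multiplicities of that fibre divided by their greatest common divisor. From S_i·Σ_j m_jS_j ≡ 0 we obtain the identity underlying Zariski's lemma:

$$-V^2\equiv\sum_{i<j}\frac{(a_im_j-a_jm_i)^2}{m_im_j}\;S_i\cdot S_j .$$

Each S_i·S_j is an effective integral 1-cycle, and each nonzero coefficient is at least 1/M². So (5.2) becomes a finite sum over curves,

$$c_2(Y)\equiv\sum_C\lambda_C\,C,\qquad\lambda_C\ge\frac1{2M^2}.$$

The sum is nonempty, because c₂(Y)·H = c₂(X)·H > 0. Every curve in it has degree at most 2M²·(c₂(X)·H). Every curve in it is also bounded, because c₂(Y) is g-invariant. ∎

*Proof of Theorem 3.1.* The constant M depends only on b₂(X). So we may take N = 2M²·(c₂(X)·H) in Proposition 3.3. Proposition 5.2 then contradicts (P4). ∎

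## 6. Proofs of the main results

We return to the complex numbers.

**Proposition 6.1.** *A simply connected Calabi–Yau threefold X has no wild automorphism.*

*Proof.* Suppose f is wild, so that it has no periodic point. After passing to an iterate, Lemmas 3.2 and 2.1 give a nonzero invariant nef rational class D that vanishes on bounded curves. By Theorem 3.1 there is a bounded curve. The closure of the union of all curves in its numerical class is periodic, so it equals X. Hence X is covered by curves of D-degree zero.

The nef reduction theorem [BCE, Theorem 2.1] gives an almost holomorphic dominant rational map from X, with connected fibres, that has two properties:

- D is numerically trivial on its general fibres;
- it contracts every curve of D-degree zero through a very general point.

Its base has dimension at most two by the previous paragraph, and at least one because D ≢ 0. The fibre through a very general point is the union of the curves of D-degree zero through that point. Since D is invariant, f permutes the very general fibres.

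Let T ⊂ Hilb(X) be the closure of the family of general fibres, and let U → T be the universal family. Then f acts on T and U, and U → X is equivariant and birational. The locus in X over which U → X is not an isomorphism is closed, proper and invariant, so it is empty.

We obtain an equivariant surjective morphism X → T with 1 ≤ dim T ≤ 2. The automorphism induced on T is wild. So T is an abelian variety by [RRZ, Theorem 6.5], which contradicts q(X) = 0. ∎

*Proof of Theorem A.* It suffices to find a periodic subvariety of dimension at most one. Indeed, if there is no periodic point, an iterate acts wildly on any periodic curve, which is then smooth elliptic. Automorphisms lift to the finite universal cover, so we may assume that X is simply connected.

Suppose that there is no periodic point or curve. On every periodic surface S an iterate acts wildly, so S is an abelian surface. Its normal bundle is trivial by adjunction. Since H¹(𝒪_X) = 0, the sequence

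$$0\to\mathcal O_X\to\mathcal O_X(S)\to\mathcal O_S\to0$$

shows that h⁰(𝒪_X(S)) = 2 and that |S| is base point free.

By Proposition 6.1 a periodic surface S exists. It defines a morphism π: X → ℙ¹ with connected fibres, equivariant under an iterate. The critical locus of π is periodic and lies in finitely many fibres. So any component S′ of it is a periodic surface in a fibre.

The normal bundle of S′ is trivial, so S′ meets no other component of that fibre. The fibre is therefore mS′, and m ≥ 2 because S′ is critical. But h⁰(𝒪_X(S′)) = 2 then gives h⁰(𝒪_X(S)) ≥ m + 1 > 2, which is false.

Thus π is smooth. The homotopy sequence ℤ = π₂(ℙ¹) → π₁(S) = ℤ⁴ → π₁(X) shows that π₁(X) is infinite, a contradiction. ∎

*Proof of Theorem B.* By [OZ, Theorem 1.2] and [JW, Theorem 1.7], as recalled in the introduction, a counterexample would be a Calabi–Yau threefold. Theorem A excludes this. ∎

*Proof of Corollary C.* The variety X is smooth, since its singular locus is invariant.

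(1) By [OZ, Proposition 2.6], X has a finite étale cover A × ∏C_i. Here A is abelian, and each C_i is a simply connected Calabi–Yau manifold of odd dimension at least three that carries a wild automorphism. Since dim A ≥ q(X) ≥ d − 4, any C_i is a threefold. By Theorem A there is no such factor. So X is an étale quotient of an abelian variety, and such a variety with a wild automorphism is abelian [OZ, Proposition 2.13].

(2) The Albanese map of X is smooth and surjective with connected fibres [OZ, Lemma 2.7]. A general fibre F is not uniruled and has dimension at most three, so κ(F) ≥ 0 by the minimal model program and abundance in those dimensions. Cao and Păun [CP] proved that κ(X) ≥ κ(F) for fibrations over abelian varieties. Now apply (1). ∎

**Example 6.2.** Periodic points need not exist in Theorem A. Take two general rational elliptic surfaces S_i → ℙ¹ with zero section, and choose sections σ_i of infinite order. Let B_i ⊂ ℙ¹ be the countable set of points over which the fibre is singular or σ_i is torsion. After moving one base by an element of PGL₂(ℂ), we may assume that B₁ ∩ B₂ = ∅.

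The fibre product of S₁ and S₂ over ℙ¹ is then a smooth Calabi–Yau threefold [Sc]. Translation by (σ₁,σ₂) is an automorphism of it. A periodic point would lie over B₁ ∩ B₂, so there is none.

## References

- [Ba] L. Bădescu, *Algebraic Surfaces*, Springer, 2001.
- [BCE] T. Bauer, F. Campana, T. Eckl, S. Kebekus, T. Peternell, S. Rams, T. Szemberg, L. Wotzlaw, A reduction map for nef line bundles, in *Complex Geometry (Göttingen, 2000)*, Springer, 2002.
- [CLO] J. A. Chen, H.-Y. Lin, K. Oguiso, On the Kawaguchi–Silverman Conjecture for birational automorphisms of irregular varieties, arXiv preprint, 2022.
- [CP] J. Cao, M. Păun, Kodaira dimension of algebraic fiber spaces over abelian varieties, *Invent. Math.* 207 (2017).
- [CPR] S. Cantat, O. Paris-Romaskevich, Automorphisms of compact Kähler manifolds with slow dynamics, arXiv:2002.03615.
- [Gi] M. H. Gizatullin, Rational G-surfaces, *Izv. Akad. Nauk SSSR Ser. Mat.* 44 (1980).
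- [JW] J. Jia, L. Wang, Wild automorphisms of compact complex spaces of lower dimensions, arXiv:2211.12245.
- [Ki] A. Kirson, Wild automorphisms of varieties with Kodaira dimension 0, *Ann. Univ. Ferrara* 56 (2010).
- [Ko] J. Kollár, *Rational Curves on Algebraic Varieties*, Springer, 1996.
- [LS] H. Liu, R. Svaldi, Rational curves and strictly nef divisors on Calabi–Yau threefolds, *Doc. Math.* 27 (2022).
- [OZ] K. Oguiso, D.-Q. Zhang, Wild automorphisms of projective varieties, the maps which have no invariant proper subsets, arXiv:2002.04437.
- [PW] Z. Patakfalvi, J. Waldron, Singularities of general fibers and the LMMP, arXiv:1708.04268.
- [RRZ] Z. Reichstein, D. Rogalski, J. J. Zhang, Projectively simple rings, *Adv. Math.* 203 (2006).
- [Sc] C. Schoen, On fiber products of rational elliptic surfaces with section, *Math. Z.* 197 (1988).
- [XY] J. Xie, S. Yang, Dynamical Mordell–Lang problem for automorphisms of surfaces in positive characteristic, arXiv:2504.02295.
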